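# Additive functions determined by shifted primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A completely additive function with $f(p)-f(p-1)$ bounded on the primes is either a multiple of the logarithm or asymptotically normal, with variance of order $\log x$. A local limit theorem is obtained for the number of iterations of Euler's function that carry an integer to 1.

Call a real-valued function $f$ on the positive integers *admissible* if $f(mn)=f(m)+f(n)$ for all $m,n$, and if $f(p)-f(p-1)$ is bounded on the primes. These differences may be prescribed freely, and they determine $f$.

If all the differences $f(n)-f(n-1)$ were bounded, a theorem of Wirsing [15] would make $f$ a multiple of the logarithm. The admissible class is much richer. Let $I(n)$ be the number of applications of Euler's function $\phi$ needed to bring $n$ to 1. Let $F$ be the admissible function with $F(2)=1$ and $F(p)=F(p-1)$ for odd $p$. Applying $\phi$ lowers $F$ by one at even integers and preserves it at odd ones. Hence, as Shapiro [13] in effect observed,
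$$I(n)=F(n)\quad(n\text{ even}),\qquad I(n)=F(n)+1\quad(n>1\text{ odd}).\tag1$$
The choice $f(p)=f(p-1)+1$ counts the vertices in the Pratt tree of $p$. The children of a vertex $q$ are the prime factors of $q-1$, here taken with multiplicity.

Throughout, $p,q,\ell$ are primes, $x$ is large, $L=\log x$, and $\langle u(p)\rangle_x$ is the mean of $u(p)$ over $p\le x$. Terms with a nonpositive argument are omitted. Implied constants may depend on the admissible function, on an arbitrary $\varepsilon>0$, and on other fixed parameters.

Pillai [12] showed that $I(n)$ has order $\log n$. Erdős, Granville, Pomerance and Spiro [3] deduced a normal order $\alpha\log n$ from a strong form of the Elliott–Halberstam conjecture. The level sets of $F$ have been studied numerically [1], but I know of no earlier limit law for the fluctuations, even a conditional one. The classical theory takes the values of a function on the primes as given, whereas here their distribution is itself the unknown.

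**Theorem 1.** *Let $f$ be admissible and not a constant multiple of the logarithm. There are constants $\alpha$ and $\sigma>0$ such that the integers $n\le x$ with $f(n)\le\alpha L+z\sigma\sqrt L$ have frequency*
$$\frac1{\sqrt{2\pi}}\int_{-\infty}^z e^{-u^2/2}\,du+O(L^{-1/500}),$$
*uniformly in $z$. For each fixed integer $a$, including zero, the same estimate holds for the values $f(p+a)$ on the primes $p\le x$.*

In the examples above, the frequency of each single value can be found. Put
$$N(L,h)=\frac1{\sigma\sqrt{2\pi L}}\exp\Big(-\frac{(h-\alpha L)^2}{2\sigma^2L}\Big).$$

**Theorem 2.** *Let $f$ be completely additive, with $f(p)=f(p-1)+b$ for odd $p$, where $f(2)$ and $b$ are coprime integers. For some $c>0$,*
$$x^{-1}\#\{n\le x:f(n)=h\}=N(L,h)+O(L^{-1/2-c})$$
*uniformly in the integer $h$. The primes $p\le x$ with $f(p-1)=h$ have frequency $\ll L^{-1/2+\varepsilon}$. The asymptotic formula also holds for $I(n)$, with the constants belonging to $F$.*

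In particular, $I(n)$ is uniformly distributed to every fixed modulus, and its most popular value has frequency asymptotic to $(2\pi\sigma^2L)^{-1/2}$. For comparison, Elliott's concentration bound on shifted primes [2], which is best possible for general additive functions, saves at most a factor $(\log L)^{1/2}$.

The proofs use one recent result. It is Theorem 3 of a preprint of Hughes [7], which develops the methods of OpenAI [11] and of Lü, Wang and Wu [10]. Its author reports a formal verification from published hypotheses. All the other results that I quote are standard. Let $\Lambda_w(n)$ equal $\prod_{\ell\le w}(1-1/\ell)^{-1}$ if $n$ has no prime factor up to $w$, and zero otherwise.

**Lemma 1** (Hughes). *There is an absolute constant $B$ such that, for fixed $a\ne0$ and $w=L^B$,*
$$\sum_{p\le x}g(p+a)\log p=\sum_{n\le x}\Lambda_w(n)g(n+a)+O(xL^{-1/2+\varepsilon}),$$
*uniformly over multiplicative functions with $|g|\le1$.*

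If $|G(p)-G(p-1)|\le C$ for an admissible $G$, induction gives $|G(p)|\le C(2\log p/\log2-1)$. Indeed, this holds for $p=2,3$, and otherwise $p-1$ has at least two prime factors, counted with multiplicity. Thus
$$G(n)\ll\log n.\tag2$$
Write $\tau$ for the divisor function.

**Lemma 2.** *Let $G$ be admissible, $t$ real and $g=e^{itG}$. Put*
$$E=\exp\sum_{p\le x}\frac{|g(p)-1|}p,\qquad \Delta=L^{-1/3}+(|t|+L^{-1})E(\log L)^5.$$
*For each fixed integer $a$, uniformly in $t$,*
$$\sum_{p\le x}g(p+a)\log p=\sum_{n\le x}g(n)+O(x\Delta),\tag3$$
$$\sum_{n\le x}g(n)(L-\tau(n))\ll xL\Delta.\tag4$$

*Proof.* Write $g=1*g_0$, so that $|g_0(p^j)|=|g(p)-1|\ll\min(1,|t|\log p)$. Then $\sum_{r\le x}|g_0(r)|/r\ll E$. The usual bound for nonnegative multiplicative functions [14, Chapter III.3] gives $\sum_{r\le y}|g_0(r)|\ll yE/\log y$ for $2\le y\le x$. In particular,
$$\sum_{n\le x}g(n)=x\sum_{r\le x}g_0(r)/r+O(xE/L).$$

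For $a\neq0$, the main term in Lemma 1 is
$$\sum_{r\le x}g_0(r)\sum_{m\le x/r}\Lambda_w(mr-a)+O(\log L).$$
The inner sum is always $\ll(x/r)\log L$. The sum of $|g_0(r)|/r$ over those $r$ with a prime factor up to $w$ is $\ll E|t|\log L$. Over $r>x\exp(-(\log L)^3)$ it is $\ll EL^{-1}(\log L)^3$. For every other $r$, the fundamental lemma of the sieve evaluates the inner sum as $(x/r)(1+O(1/L))$. This proves (3), with only four powers of $\log L$ in $\Delta$. The case $a=0$ follows from $g(p)=g(p-1)+O(|t|)$.

Now use that case, at each $x/m$, in
$$L\sum_{n\le x}g(n)+O(x)=\sum_{n\le x}g(n)\log n=\sum_{m\le x}g(m)\sum_{d\le x/m}\Lambda(d)g(d).$$
Higher prime powers contribute $O(x)$. The main terms sum to $\sum_{n\le x}g(n)\tau(n)$, and the errors to $O(xL\Delta)$. ∎

Relation (4) says that a value of $G$ at scale $L$ resembles a sum of independent values at scales $UL$ and $(1-U)L$, with $U$ uniform on $[0,1]$. Ford, Konyagin and Luca [5] modelled Pratt trees by random fragmentation, and Janson and Neininger [9] proved normal laws for the size of random fragmentation trees.

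The error term is the obstacle to a similar conclusion here. Lemma 1 cannot detect a set of primes of frequency $L^{-1/2}$. If $G$ had size $L$ on such a set, it would swamp a variance of order $L$. The next two lemmas exclude this by showing that all moments of an admissible function grow at compatible rates. The device of leaving primes up to a power of $L$ out of a sieve is taken from [2].

**Lemma 3.** *Fix $A>0$, and put $W=L^{8A+56}$. Let $x^{1/2}\le X\le x$ and $0\le\xi(q),\psi(m)\le1$. Define*
$$\Sigma=\sum_{\substack{q,m>W,\ qm\le X\\ qm+1\ \mathrm{prime}}}\xi(q)\psi(m),\qquad \Sigma_0=\sum_{\substack{q,m>W\\ qm\le4X}}\xi(q)\psi(m).$$

(i) *We have $\Sigma\ll\Sigma_0L^{-1}\log L+XL^{-A}$.*

(ii) *Uniformly for integers $1\le k\le W$, the part of $\Sigma$ with $k(qm+1)+1$ also prime is $\ll\Sigma_0L^{-2}(\log L)^2+XL^{-A}$.*

(iii) *If $\psi=1$, then $\Sigma\le c_0XL^{-1}\sum_{q\le x}\xi(q)/q+O(XL^{-A})$, where $c_0$ is absolute.*

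*Proof.* Cover the range by $O(L^2)$ disjoint boxes $Q<q\le2Q$, $M<m\le2M$, with $Q,M\ge W$ and $QM\le X$. In (i) and (ii) sift by the primes $2W<\ell<X^{1/100}$. In (iii) use all odd primes below $X^{1/100}$. Apart from negligibly many small values, $qm$ avoids $s$ reduced classes modulo each sifting prime, where $s=2$ in (ii) and $s=1$ otherwise.

Apply the upper bound weights of the fundamental lemma [8, Lemma 6.3]. They are bounded by 1 and supported on squarefree $d\le X^{1/4}$. Detect the $s^{\omega(d)}$ classes modulo $d$ by characters. With an absolute implied constant, the principal characters contribute
$$\ll\sum_{q,m}\xi(q)\psi(m)\prod_{\ell\nmid qm}\Big(1-\frac s{\ell-1}\Big),$$
where $\ell$ runs over the sifting primes. In (i) and (ii) the product is $\ll(L^{-1}\log L)^s$, since $qm$ has only $O(L)$ prime factors. In (iii) it is $\ll L^{-1}\prod_{\ell\mid m,\ \ell>2}(\ell-1)/(\ell-2)$, and this last product has bounded mean. We obtain the stated main terms.

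It remains to bound the other characters on a single box. A class modulo $d$ contains $\ll XL/d$ products $qm$, and $\sum_{d\le X}4^{\omega(d)}/\phi(d)\ll L^4$. The moduli with $2^{\omega(d)}>W^{1/8}$ therefore give a remainder $\ll XL^5W^{-1/8}$.

For the other moduli write $d=d_1d_2$, where $d_1$ is the conductor. For fixed $d_2$ and $W^{1/4}\le Z\le X^{1/4}$, Cauchy's inequality and the large sieve give
$$\sum_{Z<d_1\le2Z}\frac1{\phi(d_1)}\sum_{\chi\bmod d_1}^{*}\Big|\sum_{(qm,d_2)=1}\xi(q)\psi(m)\chi(qm)\Big|\ll\frac{\{(Z^2+Q)(Z^2+M)QM\}^{1/2}}Z\ll XW^{-1/4}.$$
Sum over dyadic $Z$, and over $d_2$ with weight $1/\phi(d_2)$. Allowing for $W^{1/8}$ classes, the total is $\ll XL^2W^{-1/8}$.

Conductors $1<d_1\le W^{1/4}$ occur only in (iii). There are at most $W^{1/2}$ such characters modulo $d$, and for each of them $\sum_m\chi(m)\ll\tau(d)W^{1/4}$. They contribute $\ll QW^{3/4}L^2\le XL^2W^{-1/4}$. The remainders from all boxes total $O(XL^7W^{-1/8})=O(XL^{-A})$. ∎

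For an admissible $G$ and integers $r\ge0$, set
$$A_r(x)=\sum_{q\le x}\frac{|G(q)|^r}q,\qquad \gamma_r=\limsup_{x\to\infty}\frac{\log(1+A_r(x))}{\log L},\qquad\beta=\gamma_1.$$
By (2), $0\le\beta\le1$.

**Lemma 4.** *For every $r\ge1$ we have $\gamma_r=r\beta$. The mean of $|G(n)|^r$ over $n\le x$, and that of $|G(p)|^r$ over $p\le x$, are $\ll L^{r\beta+\varepsilon}$.*

*Proof.* The sequence $\gamma_r$ is convex by Cauchy's inequality, and $0=\gamma_0\le\gamma_r$. It is therefore nondecreasing and superadditive, and $\gamma_j+\gamma_{r-j}\le\gamma_1+\gamma_{r-1}$ for $0<j<r$.

Let $G^*$ be completely additive with $G^*(q)=|G(q)|$. Expanding the power and grouping equal primes gives, for $y\le x$,
$$\sum_{n\le y}G^*(n)^r\ll y\sum_{\substack{r_1+\dots+r_s=r\\ r_1,\dots,r_s\ge1}}A_{r_1}(x)\cdots A_{r_s}(x)\ll yL^{\gamma_r+\varepsilon}.\tag5$$
Fix $r\ge2$ and put $\nu=\gamma_1+\gamma_{r-1}$. The main step is the inequality
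$$\sum_{p\le x}|G(p)|^r\le\frac xL\big(c_1A_r(x)+O(L^{\nu+\varepsilon})\big),\tag6$$
in which $c_1=c_0+1$ does not depend on $r$.

Take $A=r+2$ in Lemma 3. Call $p$ *short* if $p-1=mq$ with $m\le W$. Starting from $p_0=p$, write $p_{j-1}=m_jp_j+1$, with $m_j\le W$ and $p_j$ prime, for as long as $p_{j-1}$ is short.

Long chains are removed by a sieve, as in [5]. If the process lasts for $J=r+1$ steps, then $p_0,\dots,p_J$ are the values at $p_J$ of pairwise nonproportional linear forms with coefficients $L^{O(1)}$. Sifting by primes exceeding their coefficients and determinants bounds the number of these $p\le x$ by
$$\ll\sum_{m_1,\dots,m_J\le W}\frac x{m_1\cdots m_J}\Big(\frac{\log L}L\Big)^{J+1}\ll xL^{-r-1}.$$
By (2) they contribute $O(x/L)$ to (6).

Otherwise we reach a prime $p_j$ that is not short, with $0\le j<J$ and $p_j\le X=x/(m_1\cdots m_j)$. Then $|G(p)|\le H(p_j-1)$, where $H=G^*+C'\log L$ for a suitable constant $C'$. Define $R$ by
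$$H(n)^r=\sum_{q\mid n,\ q>W}|G(q)|^r+R(n).$$
For $n,y\le x$ we have $0\le R(n)\ll L^r$ and
$$\sum_{n\le y}R(n)\ll yL^{\nu+\varepsilon}.\tag7$$
To see this, expand as in (5). The terms with $s\ge2$, and those containing $C'\log L$, are of the required size. What remains of the term $s=1$ comes from primes $q\le W$ and from higher prime powers, and is $O(y(\log L)^r)$.

Only $O(X/W)$ integers up to $X$ have no prime factor above $W$, or have a repeated one. After summing over $m_1,\dots,m_j$, we may discard the cases in which $p_j-1$ is such an integer, at a cost $O(x/L)$. In the remaining cases, each prime $q>W$ dividing $p_j-1$ has a cofactor $m>W$ prime to $q$, and there is at least one such $q$. Expanding $R(qm)$ by means of $H(qm)=|G(q)|+H(m)$, we find
$$|G(p)|^r\le\sum_{\substack{qm=p_j-1\\ q,m>W}}\Big(|G(q)|^r+R(m)+\sum_{0<k<r}\binom rk|G(q)|^kH(m)^{r-k}\Big).\tag8$$

Sum over $p_j\le X$ and then over $m_1,\dots,m_j$, noting that $\sum(m_1\cdots m_j)^{-1}\ll(\log L)^j$. By Lemma 3(i), (5) and (7), all terms of (8) except $|G(q)|^r$ contribute $O(xL^{\nu-1+\varepsilon})$. When $j\ge1$, the number $m_jp_j+1$ is prime, so by Lemma 3(ii) the term $|G(q)|^r$ contributes $O(xL^{-2+\varepsilon}A_r(x))$. When $j=0$, Lemma 3(iii) bounds its contribution by $c_0xL^{-1}A_r(x)+O(x/L)$. This proves (6).

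Partial summation now gives, for large $v$,
$$A_r(e^v)\le2c_1\int_1^vA_r(e^u)\frac{du}u+O(v^{\nu+\varepsilon}).$$
By Gronwall's inequality, $\gamma_r\le\max(2c_1,\gamma_1+\gamma_{r-1})$. Hence $\gamma_r\le2c_1+r\beta$ for every $r$. Superadditivity gives
$$kr\beta\le k\gamma_r\le\gamma_{kr}\le2c_1+kr\beta.$$
Letting $k\to\infty$ shows that $\gamma_r=r\beta$. The moment bounds follow from (5) and (6), and from Cauchy's inequality when $r=1$. ∎

I next need a lower bound for the growth of $G$. For a completely multiplicative $g$ of modulus 1, put
$$D(v)=\sum_{p\le e^v}|1-g(p)|^2/p.$$
Since $|1-g|^2=2-2\operatorname{Re}g$, partial summation gives, for fixed $\delta>0$ and large $v$,
$$\operatorname{Re}\langle g(p)\rangle_y\le1-\delta\ \text{ for all }v\le\log y\le\tfrac32v\quad\Longrightarrow\quad D(\tfrac32v)-D(v)\ge\tfrac12\delta.\tag9$$

Let $X_q$ be independent nonnegative integer-valued random variables with $\mathbb P(X_q\ge j)=1/\phi(q^j)$, and let $y=x^{1/K}$. The Kubilius model for shifted primes (see [4]) compares $(X_q)_{q\le y}$ with the exponents of the primes $q\le y$ in $p-1$, for $p\le x$. Their distance in total variation is arbitrarily small if $K$ is large and $x\ge x_0(K)$.

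For the larger primes, and any numbers $e_q\ge0$, we have
$$\Big\langle\min\Big(1,\sum_{q^j\|p-1,\ q>y}je_q\Big)\Big\rangle_x\ll\frac1K+K^2\Big(\sum_{y<q\le x}\frac{e_q^2}q\Big)^{1/2},\tag{10}$$
with an absolute constant, if $K\ge2$ and $x\ge x_0(K)$. Indeed, the sieve bounds the number of $p$ for which $p-1$ has a prime factor above $x/y$ by $\ll xL^{-2}\sum_{m\le y}1/\phi(m)\ll\pi(x)/K$. A repeated prime factor above $y$ occurs $O(x/y)$ times. For $q\le x/y$, Brun–Titchmarsh gives $\pi(x;q,1)\ll K\pi(x)/q$. Cauchy's inequality completes the proof of (10).

If $X_q'$ is an independent copy of $X_q$, then
$$1-|\mathbb E\,g(q)^{X_q}|^2=\tfrac12\,\mathbb E\,|g(q)^{X_q-X_q'}-1|^2\asymp|1-g(q)|^2/q.$$
Take $e_q=|1-g(q)|$ in (10). For each $\varepsilon>0$ we obtain $K\ge2$ and $\rho>0$ such that, for large $x$, the condition $D(L)-D(L/K)\le\rho$ implies
$$1-c_2D(L/K)-\varepsilon\le|\langle g(p-1)\rangle_x|\le e^{-c_3D(L/K)}+\varepsilon.\tag{11}$$
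Here $c_2,c_3>0$ are absolute, and the statement is uniform in $g$.

**Lemma 5.** *For each $\delta>0$ there are $\rho,c,v_0>0$ with the following property. Suppose that $v\ge v_0$ and $D(v)\ge\delta$. Suppose also that, for some $|\zeta|=1$, we have $|g(p)-\zeta g(p-1)|\le\rho$ for all $p>e^v$. Then $D(u)\ge c\log(u/v)-1$ for $u\ge v$.*

*Proof.* Choose $\varepsilon>0$ with $e^{-c_3\delta}\le1-4\varepsilon$. Take $K$ and $\rho\le\varepsilon/2$ as in (11). Suppose that $D(2Kv)-D(v)<\rho$. For $Kv\le L\le\frac32Kv$, (11) gives $|\langle g(p-1)\rangle_x|\le1-3\varepsilon$, and so $|\langle g(p)\rangle_x|\le1-\varepsilon$. This contradicts (9). Thus $D(2Kv)\ge D(v)+\rho$. The hypotheses persist when $v$ increases, so we may iterate. ∎

**Lemma 6.** *If $G$ is admissible and not identically zero, then $\beta>0$.*

*Proof.* Let $|G(p)-G(p-1)|\le C$ and $G(\ell)\ne0$. First suppose that $\sum\min(1,G(q)^2)/q$ converges. Since $X_\ell$ is unbounded, there is a $\delta>0$ such that $\mathbb P(|G(\ell)X_\ell+z|>C+2)\ge\delta$ for every real $z$. Apply the Kubilius model and (10), with $e_q=\min(1,|G(q)|)$ and a large fixed $K$. For all large $x$, a proportion at least $\delta/2$ of the primes $p\le x$ satisfy $|G(p-1)|>C+1$, and hence $|G(p)|>1$. This contradicts the convergence of the series.

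The series therefore diverges. Write $D_t$ for the function $D$ belonging to $e^{itG}$, and take the constants of Lemma 5 with $\delta=1$. Since
$$\int_0^{\rho/C}|1-e^{itz}|^2\,dt\gg\min(1,z^2),$$
there are $0<t\le\rho/C$ and $v\ge v_0$ with $D_t(v)\ge1$. Put $K_1=e^{5/c}$. Lemma 5 gives $D_t(K_1v)\ge4$. As $|1-z^2|\le2|1-z|$ on the unit circle, $D_{t/2}(K_1v)\ge1$. By induction,
$$1\le D_{t/2^j}(K_1^jv)\le4^{-j}t^2A_2(\exp(K_1^jv)).$$
Thus $2\beta=\gamma_2\ge\log4/\log K_1>0$. ∎

Relation (4) now determines the exponent exactly. Write
$$S_j(v)=e^{-v}\sum_{n\le e^v}G(n)^j.$$

**Lemma 7.** *Let $f$ be as in Theorem 1. There are $\alpha$ and $\sigma>0$ such that $G=f-\alpha\log$ has $\beta=1/2$ and, for $v\ge1$,*
$$S_1(v)\ll v^{1/2-1/25},\qquad S_2(v)=\sigma^2v+O(v^{1-1/25}).$$

*Proof.* To begin with, let $G$ be any nonzero admissible function, so that $0<\beta\le1$. Put $\eta=\beta/12$ and $t=L^{-\beta-\eta}$. In Lemma 2 we have $E\le\exp(tA_1(x))\ll1$ and $\Delta\ll L^{-4\eta}$. Lemma 4 gives
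$$\sum_{n\le x}|G(n)|^r\tau(n)=\sum_{mn\le x}|G(m)+G(n)|^r\ll xL^{1+r\beta+\varepsilon}.$$
Subtract from (3) and (4) the same relations with $t=0$. Take imaginary and real parts, and use $\sin z=z+O(|z|^3)$ and $1-\cos z=z^2/2+O(z^4)$. The result is
$$\sum_{n\le x}G(n)^j(L-\tau(n))\ll xL^{1+j\beta-\eta}\qquad(j=1,2),\tag{12}$$
$$x^{-1}\sum_{p\le x}G(p)^2\log p=S_2(L)+O(L^{2\beta-\eta}).\tag{13}$$
Moreover,
$$\sum_{mn\le x}G(n)^j=\sum_{n\le x}G(n)^j\lfloor x/n\rfloor=x\int_0^LS_j(v)\,dv+O(xL^{j\beta+\varepsilon}).$$
Thus (12) with $j=1$ has the form
$$vS(v)=2\int_0^vS(u)\,du+O(v^{1+\theta}),\tag{14}$$
with $S=S_1$ and $\theta=\beta-\eta<1$.

Whenever (14) holds, $v^{-2}\int_0^vS$ has derivative $O(v^{\theta-2})$ almost everywhere. If $0<\theta\ne1$, it follows that $S(v)=c'v+O(v^\theta)$ for a constant $c'$, which may be taken to be zero if $\theta>1$.

Applied to $f$, this gives an $\alpha$ such that the mean of $f$ is $\alpha L+o(L)$. From now on let $G=f-\alpha\log$, which is admissible and nonzero, and let $\beta,\eta$ belong to it. Its mean is $o(L)$, so $S_1(v)\ll v^{\beta-\eta}$. Consequently
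$$\sum_{mn\le x}G(m)G(n)\ll xL^{\beta-\eta}\sum_{m\le x}|G(m)|/m\ll xL^{1+2\beta-\eta+\varepsilon}.$$
Now (12) with $j=2$ shows that $S_2$ satisfies (14) for any $\theta\ne1$ in $(2\beta-\eta,2\beta)$. Hence $S_2(v)=c'v+O(v^\theta)$.

If $c'=0$, then (13) and partial summation give $2\beta=\gamma_2\le\theta$, which is false. Thus $\theta<1$ and $c'=\sigma^2>0$. Now (13) gives $2\beta\le1$, while Lemma 4 gives $2\beta\ge1$. So $\eta=1/24$, and we may take $\theta=1-1/25$. ∎

*Proof of Theorem 1.* Let $G$ be as in Lemma 7, and put
$$g=e^{itG},\qquad |t|\le L^{-1/2+1/500},\qquad v_1=L^{49/50}.$$
Then $|t|v_1^{1/2}\le L^{-1/125}$. Splitting the primes at $e^{v_1}$ gives $E\ll(L/v_1)^2=L^{1/25}$. Thus Lemma 2 holds with $\Delta\ll L^{-1/4}$ at every cutoff $e^v$ with $v_1\le v\le L$.

Compare $g$ with $g_1(n)=n^{-\sigma^2t^2/2}$, and write
$$Y(v)=e^{-v}\Big|\sum_{n\le e^v}(g(n)-g_1(n))\Big|.$$
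For $0\le v\le v_1$, Taylor's formula with Lemmas 4 and 7 gives
$$Y(v)\ll v_1^{-1/25}+|t|^3v_1^{3/2+\varepsilon}\ll L^{-3/125+\varepsilon}.$$

By partial summation, $g_1$ satisfies (4) with error $O(x)$. Subtract the two relations and use $g\tau-g_1\tau=(g+g_1)*(g-g_1)$. With $X=e^v$ and $v_1\le v\le L$, we obtain
$$vY(v)\le\frac2X\sum_{m\le X}\Big|\sum_{n\le X/m}(g(n)-g_1(n))\Big|+O(vL^{-1/4})=2\int_0^vY(u)\,du+O(vL^{-1/4}).$$
In the last step, replacing $m$ by a point of $[m,m+1]$ changes the inner sum by $O(1+X/m^2)$.

Hence the derivative of $v^{-2}\int_0^vY$ is at most $O(v^{-2}L^{-1/4})$. Integrating from $v_1$ to $L$ yields
$$Y(L)\ll(L/v_1)(L^{-3/125+\varepsilon}+L^{-1/4})\ll L^{-1/300}.$$
In (3), replacing the weights $x^{-1}\log p$ by $1/\pi(x)$ costs $O(1/L)$. Therefore both $x^{-1}\sum_{n\le x}g(n)$ and $\langle g(p+a)\rangle_x$ equal
$$e^{-\sigma^2t^2L/2}+O(L^{-1/300}).\tag{15}$$

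Put $t=s/\sqrt L$ and apply Esseen's smoothing inequality on $|s|\le L^{1/500}$. For $|s|\le1/L$ use (2), which shows that the characteristic functions are $1+O(|s|\sqrt L)$. This gives the normal law for $G/(\sigma\sqrt L)$ with error $O(L^{-1/500})$. Finally, $\log n$ and $\log(p+a)$ are $L+O(\log L)$ outside sets of frequency $O(1/L)$, so they may be replaced by $L$. ∎

For the local theorem the remaining frequencies must be controlled. From here on $f$ is as in Theorem 2. It is integer-valued and nonzero, so it is not a multiple of the logarithm. Put $T=L^{-1/2+1/600}$.

**Lemma 8.** *There is a $c_4>0$ such that $\sum_{m\le y}e^{itf(m)}\ll yL^{-c_4}$, uniformly for $T\le|t|\le\pi$ and $\log y\ge L^{1-1/600}$.*

*Proof.* Let $g(n)=e^{itf(n)}n^{-i\lambda}$, where $|\lambda|\le L$. For odd $p$,
$$g(p)=e^{itb}g(p-1)(1-1/p)^{i\lambda}.\tag{16}$$
I first show that $D(2T^{-2})\ge\delta$, for a $\delta>0$ depending only on $f$. There are three ranges to consider.

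Suppose that $|t|,|\lambda|\le t_0$, a small constant. We have $g(p)=e^{itG(p)}p^{i(\alpha t-\lambda)}$ and $\langle\log(z/p)\rangle_z\ll1$. For $t^{-2}\le\log z\le\frac32t^{-2}$, estimate (15) therefore gives
$$|\langle g(p)\rangle_z|\le e^{-\sigma^2/2}+O(t_0^{1/150}).$$
The assertion follows from (9).

Suppose next that $|\lambda|\ge\lambda_0$, a large constant, and that $D(\log|\lambda|)<\delta$. By (9) there is a $z$ with $|\lambda|^{2/3}\le z\le|\lambda|$ and $\langle|1-g(p)|^2\rangle_z\le4\delta$. Given $|\zeta|=1$ and a small $\kappa>0$, consider the $u\in(z/2,z]$ for which $|(1-1/u)^{i\lambda}-\zeta|\le\kappa$. They lie in $O(|\lambda|/z)$ intervals of length $O(\kappa z^2/|\lambda|)$. Since $z^2/|\lambda|\ge z^{1/2}$, Brun–Titchmarsh shows that these contain $O(\kappa\pi(z))$ primes.

For a suitable absolute $\kappa$, at least a quarter of the primes up to $z$ thus have $|(1-1/p)^{i\lambda}-\zeta|>\kappa$, whatever $\zeta$ may be. By (16),
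$$|\langle g(p-1)\rangle_z|\le1-\kappa^2/8+2\sqrt\delta+O(1/\pi(z)).$$
This contradicts the lower bound in (11) if $\delta$ is small and $\lambda_0$ is large.

The remaining pairs $(t,\lambda)$ lie in a compact set omitting the origin. It suffices to show that $g(2),g(3),g(5),g(7)$ are not all 1 there. If they were, (16) would give
$$e^{itb}=(3/2)^{i\lambda}=(5/4)^{i\lambda}=(7/6)^{i\lambda}.$$
As $6/5$ and $9/7$ are multiplicatively independent, $\lambda=0$. Then $e^{itb}=e^{itf(2)}=1$, and coprimality forces $t=0$.

By (16), Lemma 5 now applies at $v=2T^{-2}=2L^{1-1/300}$. It gives $D(\log y)\gg\log L$, uniformly in $t$ and $\lambda$. Halász's theorem [14, Chapter III.4] bounds the mean of $e^{itf}$ up to $y$ by $O((1+M)e^{-M}+L^{-1/2})$, where $M=\frac12\min_{|\lambda|\le L}D(\log y)$. The lemma follows. ∎

*Proof of Theorem 2.* The argument passes repeatedly between primes and integers. Suppose that for some $0\le\gamma\le1/2$,
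$$\max_h\sum_{n\le y,\ f(n)=h}\Lambda(n)\ll y(\log y)^{-\gamma}\qquad(y\ge2).\tag{17}$$
This is true for $\gamma=0$. Let $V$ be smooth and supported in $[1/4,2]$. Put $\|V\|=\max_{0\le j\le3}\sup|V^{(j)}|$ and $c_5=\min(c_4,1/1200)$. I claim that
$$\sum_{f(n)=h}V(n/x)=xN(L,h)\int V+O(\|V\|xL^{-\gamma-c_5}).\tag{18}$$

We may take $\|V\|=1$. The left side is $(2\pi)^{-1}\int_{-\pi}^\pi e^{-ith}P(t)\,dt$, where $P(t)=\sum_nV(n/x)e^{itf(n)}$. For $|t|\le T$, (15) and partial summation give
$$P(t)=xe^{i\alpha tL-\sigma^2t^2L/2}\int V+O(xL^{-1/300}).$$
This range supplies the main term of (18), with error $O(xL^{-1/2-1/600})$.

For $|t|>T$, use $\log=1*\Lambda$ twice, as in the proof of Halász's theorem by Granville, Harper and Soundararajan [6]. This gives
$$P(t)=\sum_{d_1,d_2,m}\frac{\Lambda(d_1)\Lambda(d_2)}{\log(d_1d_2m)\log(d_2m)}V\Big(\frac{d_1d_2m}x\Big)e^{itf(d_1d_2m)}+O(x/L),$$
where the error accounts for prime powers.

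Divide $d_1,d_2,m$ into dyadic intervals beginning at $2^j,2^k,2^l$. Here $j,k\ge1$, $l\ge0$, and $j+k+l=L/\log2+O(1)$. Replace the denominator by $L(k+l)\log2$. The total cost is
$$\ll xL^{-1}\sum_{k,l}(k+l)^{-2}\ll xL^{-1}\log L.$$
Separate the variables by writing $V(u)=\int\widetilde V(\lambda)u^{i\lambda}\,d\lambda$, where $\widetilde V(\lambda)\ll(1+|\lambda|)^{-3}$.

By Parseval's identity and (17), uniformly in $\lambda$,
$$\int_{-\pi}^\pi\Big|\sum_{2^j\le d<2^{j+1}}\Lambda(d)d^{i\lambda}e^{itf(d)}\Big|^2dt\ll4^jj^{-\gamma}.$$
The sum over $m$ is always $O(2^l)$. If $l\ge l_0=2L^{1-1/600}$, then Lemma 8 and partial summation bound it by $O(2^l(1+|\lambda|)L^{-c_4})$. Cauchy's inequality in $t$ now gives
$$\int_{T\le|t|\le\pi}|P(t)|\,dt\ll\frac xL\sum_{j,k,l}\frac{(jk)^{-\gamma/2}}{k+l}\big(L^{-c_4}+1_{l<l_0}\big)+\frac{x\log L}L.$$

For fixed $s=k+l$, the sum of $k^{-\gamma/2}/s$ is $\ll s^{-\gamma/2}$. Its part with $l<l_0$ is $\ll s^{-\gamma/2}(l_0/s)^{1/2}$. Summing over $j+s=L/\log2+O(1)$ bounds the integral by
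$$\ll xL^{-\gamma}\big(L^{-c_4}+(l_0/L)^{1/2}\big)\ll xL^{-\gamma-c_5}.$$
This proves (18).

Take a fixed nonnegative $V$ that is at least 1 on $[1/2,1]$, and sum dyadically. Each value of $f$ is then taken by $\ll xL^{-\gamma'}$ integers up to $x$, where $\gamma'=\min(1/2,\gamma+c_5)$. Apply Lemma 1 to $e^{itf}$ with $a=-1$, and integrate against $e^{-ith}$. Since $\Lambda_w\ll\log L$,
$$\sum_{p\le x,\ f(p-1)=h}\log p\ll xL^{-\gamma'}\log L+xL^{-1/2+\varepsilon}.$$
As $f(p)=f(p-1)+b$ for odd $p$, (17) holds with every exponent below $\gamma'$. The constant $c_5$ does not depend on $\gamma$, so finitely many repetitions give (17) for any prescribed $\gamma<1/2$. This proves the assertion about primes.

Now take $\gamma=1/2-c_5/2$ and $c=c_5/8$. Bound the indicator of $(1/2,1]$ above and below by functions $V$ with $\int V=1/2+O(L^{-c})$ and $\|V\|\ll L^{3c}$. Then (18) gives
$$\#\{x/2<n\le x:f(n)=h\}=\tfrac12xN(L,h)+O(xL^{-1/2-c}).$$
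Both partial derivatives of $N(L,h)$ are $O(1/L)$. Summing this formula at $x/2^j$ for $0\le j\le2\log L$, and counting the smaller integers trivially, proves the result for $f$.

Lastly, let $C(x,h)$ count the $n\le x$ with $F(n)=h$. By (1), the number with $I(n)=h$ is
$$C(x/2,h-1)+C(x,h-1)-C(x/2,h-2)+O(1)=xN(L,h)+O(xL^{-1/2-c}).\qquad∎$$

The argument gives no closed form for $\alpha$ or $\sigma$. On the primes it gives the normal law and the exponent of the concentration function, but I have not proved the local asymptotic formula there.
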